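\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,text={6.5in,10in},centering]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\sgn}{sgn}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\epsilon}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cV}{\mathcal V}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cW}{\mathcal W}
\newcommand{\hd}{\hat d}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Existence of resonance windows for a $\phi^4$ kink scattering off an attractive point impurity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the scattering of a $\phi^4$ kink by an attractive point impurity of strength $\eps$. Simulations dating from 1992 show that the impurity reflects the kink when the incoming speed lies in certain narrow windows. This effect has been analysed in finite dimensional truncations. We prove that it occurs in the wave equation itself, for every sufficiently small $\eps$. We first show, by an analysis in complex time, that the critical speed is asymptotic to $v_c=\Theta\eps^{1/6}e^{-\pi/(2\sqrt\eps)}$, where $\Theta$ is strictly larger than its Melnikov approximation. We then justify a recursion for the internal mode of the kink and prove that an escaping kink never returns. It follows that, for each fixed $n\ge2$, there are at least of order $v_c^{1-n}$ windows in which the kink crosses the impurity exactly $n$ times and then escapes. For even $n$ the kink is totally reflected.
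\end{abstract}

\section{Introduction}

We consider the $\phi^4$ wave equation with a point impurity,
\begin{equation}\label{pde}
\phi_{tt}-\phi_{xx}+(1-\eps\delta_0(x))W'(\phi)=0,\qquad W(\phi)=\tfrac12(1-\phi^2)^2,
\end{equation}
where $\delta_0$ is the Dirac mass and $0<\eps\ll1$. Thus $\phi$ is continuous, solves the homogeneous equation for $x\ne0$, and satisfies the jump condition $[\phi_x]=-\eps W'(\phi)$ at $x=0$. When $\eps=0$ there are travelling kinks
\begin{equation}\label{kink}
\phi=\tanh\big(\gamma(x+x_0-vt)\big),\qquad \gamma=(1-v^2)^{-1/2}.
\end{equation}
We solve \eqref{pde} with the Cauchy data of \eqref{kink}, where $v>0$ and $x_0$ is large, and ask where the kink ends up.

Equation \eqref{pde} is a basic model of a domain wall meeting a defect. A rigid kink $\tanh(x-X(t))$ would move as a particle of mass $4/3$ in the well $-\frac\eps2\sech^4X$, and so would always pass through. Kivshar, Fei and V\'azquez found numerically that real kinks behave differently, first for the sine-Gordon equation \cite{KFV} and then, up to a rescaling, for \eqref{pde} \cite{FKV}. Below a critical speed the kink is pulled back after crossing the impurity. For speeds in certain \emph{resonance windows} it then leaves in the direction from which it came. Windows with three crossings were also seen in \cite{FKV}, and reflection by a square well was observed in \cite{PZ}.

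The accepted explanation goes back to the study of kink--antikink collisions by Campbell, Schonfeld and Wingate \cite{CSW}. The first crossing stores energy in an oscillation, and a later crossing returns it if the phase is right. The windows appear to form a nested hierarchy \cite{AOM}. This picture has been developed in collective coordinate ODE models by Goodman, Holmes and Weinstein \cite{GHW} and by Goodman and Haberman \cite{GH04,GH05}. The latter authors formally derived the critical speed and a separatrix map. Gomide, Guardia and Seara \cite{GGS} proved the exponentially small asymptotics of the critical speed for the two degree of freedom sine-Gordon model. These models discard the radiation, an approximation that has not been justified. For the sine-Gordon equation with a point impurity, Moroni and Plaza \cite{MP} recently established well-posedness and determined the stationary states and their stability. To our knowledge, neither the critical speed nor the existence of a resonance window has been established for \eqref{pde}.

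The aim of this paper is to settle both questions for weak impurities. There are three main results. The first is an asymptotic formula for the exponentially small amplitude which a slow kink leaves in its internal mode, with a proof that the radiation is negligible in comparison. The second is a rigorous separatrix map, which yields windows with any prescribed number of crossings. The third shows that a kink which has escaped keeps its speed for all time, so that the reflection is permanent.

For the first result we use an inner equation near a complex singularity, an idea due to Lazutkin \cite{Laz} and to Kruskal and Segur \cite{KS}. It was made rigorous for Klein--Gordon breathers in \cite{GGSZ}. Its reformulation in the Borel plane is in the spirit of \cite{HM}. The difficulty here is that a pole of the kink nearly hits the impurity, so that we must continue the solution in $x$ as well as in $t$. We make this a well-posed problem by altering $\partial_t^2$ at frequencies which do not affect the answer. The third result is an almost monotonicity property in the spirit of \cite{MMT}. As in Graf's work on $N$-body scattering \cite{Graf}, the required convexity comes from taking a maximum.

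The paper is organised as follows. In Section \ref{s:win} we state the window theorem and deduce it from the separatrix map. Section \ref{s:sep} constructs an approximate separatrix and computes the amplitude of the internal mode. In Section \ref{s:bounce} we follow the kink through its crossings, and in Section \ref{s:esc} we treat the escape. Section \ref{s:disc} discusses what remains open.

\section{Resonance window analysis}\label{s:win}

Write $H=\tanh$, $Y=\sqrt{3/2}\,\tanh\sech$, $H_X=H(\cdot-X)$ and $Y_X=Y(\cdot-X)$. The pairing $\ip fg=\int_\R fg\,dx$ is bilinear, and $\|\cdot\|$ is the $L^2$ norm. The operator $L_X=-\partial_x^2+W''(H_X)$ has continuous spectrum $[4,\infty)$ and exactly two eigenvalues, $0$ and $3$. The eigenfunctions are $H_X'$ and the internal mode $Y_X$. We have $\|Y\|=1$, and we set
\[
M=\|H'\|^2=\tfrac43,\qquad \omega=\sqrt3,\qquad \mu=\sqrt{\eps/M},\qquad \tau=\frac{\pi}{4\mu},\qquad u(X)=\mu\sech^2X .
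\]
Note that $\omega\tau=\pi/(2\sqrt\eps)$. The energy is
\[
E=\tfrac12\|\phi_t\|^2+\cV(\phi),\qquad \cV(\phi)=\int_\R\big(\tfrac12\phi_x^2+W(\phi)\big)dx-\eps W(\phi(0)),
\]
and $E_0$ denotes the same expression with $\eps=0$.

A contraction argument with d'Alembert's formula shows that \eqref{pde} is locally well-posed in $(H+H^1)\times L^2$; compare \cite{MP}. The traces of $\phi_t$ and $\phi_x$ at $x=0\pm$ are locally square integrable in time. Conservation of $E$, and the other multiplier identities below, follow by approximation with piecewise $H^2$ solutions. Since $L_X$ is coercive on the complement of $H_X'$, the usual orbital stability argument \cite{HPW} applies for small $\eps$ and $v$. The solution is global, and it has a $C^2$ \emph{position} $X(t)$ with
\begin{equation}\label{orb}
\ip{\phi-H_X}{H_X'}=0,\qquad \|\phi-H_X\|_{H^1}^2+\|\phi_t\|^2\lesssim E_0-M\lesssim\eps+v^2 .
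\end{equation}

A \emph{bounce} is a zero of $X(t)$. Let $\mathcal S_n$ be the set of speeds $v$ for which there are exactly $n$ bounces and $(-1)^{n-1}X(t)\to+\infty$ as $t\to\infty$. An \emph{$n$-bounce window} is a connected component of $\mathcal S_n$ with non-empty interior. For even $n$, the kink is totally reflected in such a window.

To define the critical speed, put $I_\alpha(\Omega)=\Omega^{\alpha-1}/\Gamma(\alpha)$ and $G(\Omega)=6(3-\Omega^2)^{-1}(4-\Omega^2)^{-1/2}$. Consider on $(0,\omega)$ the Volterra problem
\begin{equation}\label{volt}
\Omega^2q=\tfrac29\big(G\cF-I_{5/3}\big),\qquad \cF=\sum_{j\ge0}\binom{j+4}{4}I_{(5+j)/3}*q^{*j},\qquad q=O(\Omega^{2/3})\ \text{ as }\Omega\to0,
\end{equation}
where $*$ is convolution on the half line. We will show that it has a unique continuous solution, and that $\cF$ has a finite limit $\cF(\omega)>I_{5/3}(\omega)$. Set
\begin{equation}\label{vc}
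v_c=\Theta\,\eps^{1/6}e^{-\pi/(2\sqrt\eps)},\qquad \Theta=2^{13/6}3^{-3/2}\pi\,\cF(\omega),\qquad a=\tfrac23v_c .
\end{equation}
Throughout, $x_0\ge\eps^{-1/2}$ is arbitrary. The symbol $o(1)$ refers to $\eps\to0$, uniformly in $x_0$ and in the speeds considered.

\begin{theorem}\label{t:main}
Fix $N\ge2$ and a compact interval $I\subset(0,\infty)\setminus\{1\}$ of positive length. There is $c>0$ such that the following holds for all sufficiently small $\eps>0$.
\begin{enumerate}
\item[(a)] If $I\subset(1,\infty)$, then $v_cI\subset\mathcal S_1$.
\item[(b)] If $I\subset(0,1)$, then the kink bounces at least twice for every $v\in v_cI$. For each $2\le n\le N$, the interval $v_cI$ contains at least $(c/v_c)^{n-1}$ distinct $n$-bounce windows.
\end{enumerate}
\end{theorem}

This is a consequence of the following separatrix map, proved in Sections \ref{s:sep}--\ref{s:esc}. In it, $a|Z_j|$ is to leading order the amplitude of the internal mode after $j$ bounces.

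\begin{theorem}\label{t:map}
Fix $N\ge1$ and $\delta\in(0,1)$. Let $\eps$ be small and $w=v/v_c\in[\delta,1/\delta]$. There are real phases $\theta_1=0,\theta_2,\dots$, defined successively, such that $\theta_j$ is continuous in $v$ on its domain and the kink bounces at least $j$ times there. If $j\le N$, $\theta_j$ is defined and $Z_j=\sum_{l\le j}e^{i\theta_l}$, then the following holds.
\begin{enumerate}
\item[(a)] If $|Z_j|\ge w+\delta$, then $\theta_{j+1}$ is defined and
\begin{equation}\label{phase}
\theta_{j+1}-\theta_j=\frac{\sqrt3\,\pi+o(1)}{2v_c\sqrt{|Z_j|^2-w^2}} .
\end{equation}
\item[(b)] If $|Z_j|\le w-\delta$, then $v\in\mathcal S_j$, and $|\dot X|\ge v_c\big(\sqrt{w^2-|Z_j|^2}-o(1)\big)$ at all times after the last bounce.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{t:main}]
Since $|Z_1|=1$, only the count of windows needs an argument. Choose $\delta$ small and shrink $I$, so that $I\subset[4\delta,1-4\delta]$ has length $\delta/2$. Say that a closed subinterval has \emph{level} $j$ if $\big||Z_l|-1\big|\le\delta$ on it for all $l\le j$, and the values of $|Z_j|^2-w^2$ at its endpoints differ by at least $\delta^2$. The interval $I$ has level $1$.

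On an interval of level $j$ the phase $\theta_{j+1}$ is defined. With $Z_0=0$, the number $Z_je^{-i\theta_j}=1+Z_{j-1}e^{-i\theta_j}$ has real part at least $-\delta$ and modulus at least $1-\delta$. Its principal argument is therefore continuous, and
\[
|Z_{j+1}|=\big||Z_j|+e^{i\vartheta}\big|,\qquad \vartheta=\theta_{j+1}-\theta_j-\arg(Z_je^{-i\theta_j}).
\]
By \eqref{phase}, there are at least $c/v_c$ non-overlapping subintervals on which the continuous function $\vartheta$ runs between consecutive multiples of $2\pi$. At the ends of such a subinterval $|Z_{j+1}|\ge2-\delta$, so there are at least $j+2$ bounces. At some interior point $|Z_{j+1}|\le\delta$, so a neighbourhood of the corresponding speed lies in $\mathcal S_{j+1}$. Hence each subinterval contains a $(j+1)$-bounce window. It also contains an interval on which $|Z_{j+1}|$ runs from $1+\delta$ to $1-\delta$ and stays between these values. That interval has level $j+1$, since $w^2$ varies by at most $\delta$. Induction on $j$ completes the proof.
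\end{proof}

\section{Separatrix analysis in complex time}\label{s:sep}

A rigid kink arriving with zero speed obeys $\dot X=u(X)$. In this section we lift this motion to a solution of \eqref{pde}, up to a single kick of size $a$ to the internal mode and an error $o(a)$.

\begin{theorem}\label{t:sep}
For small $\eps$ there are a real $C^2$ curve $\Phi(X)=H_X+\zeta(X)$, $X\in\R$, and a $C^1$ function $\tilde u=(1+o(1))u$ with $|\tilde u'|\lesssim u$, such that
\[
\ip{\zeta}{H_X'}=0,\qquad\|\zeta\|_{H^1}+\|\partial_X\zeta\|_{H^1}\lesssim\mu u,\qquad\|\partial_X^2\zeta\|_{H^1}=o(1),
\]
and
\begin{equation}\label{res}
\tilde u^2\partial_X^2\Phi+\tilde u\tilde u'\partial_X\Phi+\cV'(\Phi)=a\beta(\mathsf t(X))Y_X+R_1(X),\qquad \mathsf t'=1/\tilde u .
\end{equation}
Here $\|R_1\|=o(u^2)$ and $\int\|R_1\|\,dX/u=o(a)$. The real function $\beta$ is bounded in $C^1$, is supported in a unit interval on which $u\asymp e^{-\tau/10}$, and satisfies $|\int\beta(t)e^{i\omega t}dt|=\omega$.
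\end{theorem}

The proof takes up the rest of this section. We set up the linear theory in Section \ref{ss:lin}. We solve the equation at frequencies below $1.7$ in Section \ref{ss:slow}, and correct it at frequencies up to $1.9$ in Section \ref{ss:fast}. Note that $1.7<\omega<1.75$, while radiation starts at frequency $2$. The amplitude is computed in Section \ref{ss:inner}, and we return to real time in Section \ref{ss:real}.

\subsection{Function spaces and linear theory}\label{ss:lin}

The odd solution $X_0$ of $\dot X_0=u(X_0)$ is given by $\mu t=X_0/2+\sinh(2X_0)/4$. For fixed $\Re X_0\neq0$, the imaginary part of the right side is concave in $\Im X_0\in[0,\pi/2]$. Its endpoint values are $0$ and $\pi/4$, and its slope at $\pi/2$ is negative. It follows that $X_0$ extends conformally to $|\Im t|<\tau$, and that $\Im X_0$ approaches $\pm\pi/2$ only as $t\to\pm i\tau$. Near $i\tau$,
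\begin{equation}\label{sing}
X_0=\frac{i\pi}2-is_0\xi^{1/3}\big(1+O(|\mu\xi|^{2/3})\big),\qquad \xi=\tau+it,\quad s_0=(3\mu)^{1/3}.
\end{equation}
We work in the strip $\Sigma=\{-\tau/2\le\Im t\le\tau-\kappa\}$, where $\kappa$ is a large constant. All functions of $t$ are continuous on $\Sigma$ and holomorphic inside. Constants are independent of $\kappa$ until it is fixed in Lemma \ref{l:fast}. Put
\[
d=|t-i\tau|,\qquad\hd=\min(d,\tau),\qquad s=(\hd/\tau)^{1/3},\qquad h=\tau-\kappa-\Im t .
\]
From \eqref{sing} and the behaviour at infinity we obtain, on $\Sigma$,
\begin{equation}\label{geom}
|\dot X_0|\asymp\frac sd,\qquad \eps s^{-6}\asymp\hd^{-2},\qquad -\tfrac12\le\Im X_0\le\tfrac\pi2-cs,\qquad\min\big(1,|X_0-\tfrac{i\pi}2|\big)\asymp s.
\end{equation}

We consider functions $f$ on $\R\setminus\{0\}$ whose restrictions to the half lines have holomorphic extensions $f_\pm$ to the half strips $\{\pm\Re x\ge0,\ 0\le\Im x\le\pi/4\}$, continuous up to the boundary. On the common edge $[0,i\pi/4]$ we write $[f]=f_+-f_-$. Let
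\[
z=\min\big(1,|x-X_0(t)+\tfrac{i\pi}2|\big),\qquad\nu=e^{-|x|/4}+e^{-|x-X_0(t)|/4}.
\]
By \eqref{geom}, $z\gtrsim s$ everywhere and $z\asymp s$ at $x=0$. For $\eta$ with $[\eta](0)=0$, let $\|\eta\|_{\cX_t}$ be the least $C$ such that
\[
|\partial_x^j\eta_\pm|\le C\nu z^{-2-j},\qquad|\partial_x^j[\eta]|\le Cz^{3-j},\qquad j=0,1.
\]
For a source $S=f+c_0\delta_0$, let $\|S\|_{\cY_t}$ be the least $C$ such that
\[
|f_\pm|\le C\nu z^{-4}(z+s/z),\qquad|[f]|\le Cz(z+s/z),\qquad|c_0|\le Cs^2 .
\]
We usually drop the subscript $t$. For $|X-X_0|\le cs$ with $c$ small, we have $|H_X|\lesssim1/z$. The definitions then give $\|\eta\|_\cY\le\|\eta\|_\cX$ and
\begin{equation}\label{prod}
\|H_X\eta_1\eta_2\|_\cY\lesssim s^{-1}\prod\|\eta_j\|_\cX,\qquad\|\eta_1\eta_2\eta_3\|_\cY\lesssim s^{-2}\prod\|\eta_j\|_\cX,\qquad\|\eps s^{-2}\delta_0\eta\|_\cY\lesssim\hd^{-2}\|\eta\|_\cX .
\end{equation}

Call a weight \emph{temperate} if its values at $t$ and $t'$ differ by at most a factor $C(1+|t-t'|)^C$. The weights $d,\hd,s$ are temperate. Integration of \eqref{geom} bounds $|X_0(t)-X_0(t')|$ both by $Cs(1+|t-t'|)^C$ and by $C\log(2+|t-t'|)$. Hence $z$, $\nu$ and both norms are temperate too.

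Let $\Pi_0$ and $\Pi_1$ be the projections which remove the $H_X'$ and the $Y_X$ component respectively. The next lemma is proved in Appendix \ref{a:res}.

\begin{lemma}\label{l:res}
Let $t\in\Sigma$ and $|X-X_0(t)|\le cs$. The functions $H_X'$ and $Y_X$ are uniformly bounded in $\cX$, and pairing with them is uniformly bounded on $\cY$. The operators $(L_X-\lambda)^{-1}\Pi_j:\cY\to\cX$ are holomorphic in $(X,\lambda)$ and uniformly bounded for $\lambda$ in compact subsets of $\{\Re\lambda<3.8\}$, with $\lambda=3$ removed if $j=0$ and $\lambda=0$ removed if $j=1$.
\end{lemma}

By Cauchy's estimate, each $X$-derivative of these objects costs a factor $1/s$. Call a path $X=X_0+y$ \emph{admissible} if $|\partial_t^jy|\le\kappa^{-1}sd^{-j}$ for $j\le2$. Along such a path, each of the first two time derivatives of these objects gains a factor $1/d$.

Let $D=i\partial_t$, so that $m(D)e^{-i\Omega t}=m(\Omega)e^{-i\Omega t}$. Multipliers act by convolution on horizontal lines. Fix two smooth symbols $m_0,m_1$, each equal to a constant outside a compact set, as follows.
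\begin{itemize}
\item $m_0$ is even, takes values in $[0,2.95]$, and equals $\Omega^2$ for $|\Omega|\le1.7$.
\item $m_1$ is complex valued, satisfies $\frac12\le\Re m_1\le3.7$, equals $\Omega^2$ on $[1,1.9]$, and takes the value $3$ only at $\Omega=\omega$.
\end{itemize}
The kernel $\check m_j$ is a Dirac mass plus a Schwartz function, so $m_j(D)$ preserves temperate bounds.

\begin{lemma}\label{l:par}
Let $X$ be admissible, $j\in\{0,1\}$, and let $\mathsf w$ be a temperate weight times a positive continuous function of $\Im t$. For large $\kappa$ there is a linear map $S\mapsto\eta$, holomorphic in $y$, such that
\[
\eta=\Pi_j\eta,\qquad\Pi_j(L_X-m_j(D))\eta=\Pi_jS .
\]
If $\|S\|_\cY\le\mathsf w$, then $\|\eta\|_\cX\lesssim\mathsf w$. If also $\|\dot S\|_\cY\le\mathsf w/d$, then $\|\dot\eta\|_\cX\lesssim\mathsf w/d$.
\end{lemma}

\begin{proof}
Let $k(X,\cdot)$ be the convolution kernel of the symbol $(L_X-m_j(\Omega))^{-1}\Pi_j$. By Lemma \ref{l:res} it is a Dirac mass plus a Schwartz function, with values in the bounded operators from $\cY$ to $\cX$. Put $\mathcal GS(t)=\int k(X(t),t-t')S(t')dt'$. Then $\Pi_j(L_X-m_j(D))\mathcal GS=\Pi_j(S-\mathcal ES)$, where
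\[
\mathcal ES(t)=\iint\check m_j(t-t')\big(k(X(t'),t'-t'')-k(X(t),t'-t'')\big)S(t'')\,dt''dt' .
\]
Since $\partial_t^lk(X(t),\cdot)=O(d^{-l})$ for $l\le2$, the operator $\mathcal E$ has norm $O(1/\kappa)$ in both weighted norms. Take $\eta=\mathcal G(1-\mathcal E)^{-1}S$.
\end{proof}

Exponential smallness will come from a shift of contour. Let $m$ be a smooth symbol of polynomial growth, supported in $[\Omega_1,\infty)$. For $l\ge1$,
\begin{equation}\label{filter}
m(D)F(t)=(me^{-l\Omega})(D)F(t+il),
\end{equation}
and the kernel on the right is $O(e^{-\Omega_1l}(1+l+|t|)^{-C})$ for every $C$, since $m$ is flat at $\Omega_1$. For compactly supported $m$ this holds for all $l\ge0$. Symbols supported in $(-\infty,\Omega_1]$ are treated in the same way, with $l<0$.

\subsection{The slow part}\label{ss:slow}

\begin{lemma}\label{l:slow}
For large $\kappa$ there is a function $\phi_0=H_X+\eta$, with $X=X_0+y$ and $\ip\eta{H_X'}=0$, which is real for real $(t,x)$ and solves
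\begin{equation}\label{mod}
\partial_t^2H_X-m_0(D)\eta-\partial_x^2\phi_0+(1-\eps\delta_0)W'(\phi_0)=0 .
\end{equation}
With $n=s/(d\hd)$, it satisfies $\|\eta\|_\cX+d\|\dot\eta\|_\cX\lesssim n$ and $|\partial_t^jy|\lesssim s\hd^{-2}d^{-j}$ for $j\le2$.
\end{lemma}

\begin{proof}
Let $y$ be odd on $\R$ and lie in the ball of radius $\kappa$ for the norm
\[
\max_{j\le2}\sup_\Sigma s^{-1}\hd^2d^j|\partial_t^jy| .
\]
Then $X$ is admissible. Write $\mathcal N=6H_X\eta^2+2\eta^3$. The $\Pi_0$ part of \eqref{mod} is the equation of Lemma \ref{l:par} with
\[
S=-\dot X^2H_X''-\mathcal N+\eps\delta_0W'(H_X+\eta).
\]
At $\eta=0$ we have $\|S\|_\cY+d\|\dot S\|_\cY\lesssim n$. Indeed $|\dot X|^2\lesssim n$, $\|H_X''\|_\cY\lesssim1$, and $\eps|H''(X)|\lesssim\mu/d\asymp s^2n$. By \eqref{prod}, the Lipschitz constant of $S$ in $\eta$ is $O(\kappa^{-2})$ on the set $\|\eta\|_\cX+d\|\dot\eta\|_\cX\le Cn$. Contraction gives $\eta$, depending holomorphically on $y$. Restricted to real $(t,x)$, the iteration preserves the symmetry $\eta(-t,-x)=-\eta(t,x)$. It also preserves reality when $y$ is real.

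Since $\eps H'H''=Muu'$, the remaining component of \eqref{mod} reads
\[
M\big(\ddot X-(uu')(X)\big)=\ip{H_X'}{\mathcal N-\eps\delta_0(W'(\phi_0)-W'(H_X))}-\ip{H_X'}{m_0(D)\eta}.
\]
The first term is $O(sd^{-2}\hd^{-2})$, by \eqref{prod} and $\eps|H'(X)|\lesssim\mu s/d$. For the second, orthogonality at time $t'$ gives
\[
\ip{H'_{X(t)}}{\eta(t')}=(t-t')\ip{\partial_tH'_{X(t)}}{\eta(t)}+O\big((1+|t-t'|)^Cn/d^2\big).
\]
As $m_0(D)$ annihilates affine functions, the second term is $O(n/d^2)$. Therefore
\[
\ddot y-(uu')'(X_0)y=f[y],\qquad|f[y]|\lesssim sd^{-2}\hd^{-2},
\]
where $f[y]$ includes the Taylor remainder of $uu'$, which is $O(|y|^2/(sd^2))$.

The function $\dot X_0f$ is odd, so by Cauchy's theorem its integral over every horizontal line vanishes. Hence $\int_{-\infty}^t\dot X_0f$ can be estimated from the nearer end of the line, and is $O(s^2d^{-2}\hd^{-2})$. We solve
\[
y(t)=\dot X_0(t)\int_0^t\dot X_0(t')^{-2}\int_{-\infty}^{t'}\dot X_0f[y]\,dt''dt' .
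\]
Taking the outer integral first horizontally and then vertically shows that it is $O(d/\hd^2)$. So the right side maps the ball of radius $\kappa$ holomorphically into a ball of fixed radius. By Cauchy's estimate it contracts the smaller ball when $\kappa$ is large. It preserves reality, which completes the proof.
\end{proof}

\subsection{The oscillatory part}\label{ss:fast}

The residual of $\phi_0$ in \eqref{pde} is $R=(m_0(D)-D^2)\eta$. Fix a real $\chi_+\in C_c^\infty(1,2)$ equal to one on $[1.7,1.9]$, and let $R_+=\chi_+(D)R$. We apply \eqref{filter} to $\dot\eta$ with $l=h$. Since $n/d\lesssim s_0d^{-2}$, this gives
\begin{equation}\label{Rplus}
\|R_+\|_\cX\lesssim s_0d^{-2}e^{-1.7h}.
\end{equation}
We remove $R_+$ by solving
\begin{equation}\label{lin}
(L_X+V-m_1(D))\psi=-R_+,\qquad V=W''(\phi_0)-W''(H_X)-\eps\delta_0W''(\phi_0).
\end{equation}
Let $\varpi=(1+|\Re t|/\tau)^{-1/2}$ for $\Re t\le0$, and $\varpi=(1+\Re t/\tau)^{C_1/\tau}$ for $\Re t\ge0$, where $C_1$ is a large constant. Put
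\[
T=e^{\tau/10},\qquad\mathsf w=s_0\varpi e^{-1.7h},\qquad\rho=d^{-1}+\hd^{-3/2}d^{-1/2}.
\]
Note that $\rho^2\lesssim1/(d\hd)$, and that $\varpi$ is bounded for $\Re t\le2T$.

\begin{lemma}\label{l:fast}
For large $\kappa$ and $C_1$, equation \eqref{lin} has a solution $\psi=bY_X+\psi^\perp$ with $|b|\lesssim\mathsf w$ and $\|\psi^\perp\|_\cX\lesssim\rho\mathsf w$. There is a holomorphic function $B$, vanishing as $\Re t\to-\infty$, such that
\begin{equation}\label{Best}
|b-e^{-i\omega t}B|+|e^{-i\omega t}\dot B|\lesssim\frac{\mathsf w}{d\hd}.
\end{equation}
For $\Re t\ge0$, the horizontal derivative of $|B|$ is $O(\rho^2\mathsf w|e^{i\omega t}|)$.
\end{lemma}

\begin{proof}
With $\psi^\perp=\Pi_1\psi$, equation \eqref{lin} becomes
\begin{gather*}
\Pi_1(L_X-m_1(D))\psi^\perp=\Pi_1\big(m_1(D)(bY_X)-V\psi-R_+\big),\\
(3-m_1(D))b=F:=\ip{Y_X}{m_1(D)\psi-V\psi-R_+}-m_1(D)b .
\end{gather*}
We have $|Y(X)|\lesssim s^{-2}(\hd/d)^{1/2}$. Together with \eqref{prod}, this gives
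\[
\|V\|_{\cX\to\cY}\lesssim\hd^{-2},\qquad\|VY_X\|_\cY\lesssim\rho,\qquad|\ip{Y_X}{V\psi^\perp}|\lesssim\rho\|\psi^\perp\|_\cX .
\]
Moreover $V_0=\ip{Y_X}{VY_X}$ satisfies $|V_0|+d|\dot V_0|\lesssim1/(d\hd)$. Since $V_0$ is real on $\R$, it follows that $|\Im V_0|\lesssim d^{-2}$.

Suppose that $|b|\le\mathsf w$. Then $\|\Pi_1m_1(D)(bY_X)\|_\cY\lesssim\mathsf w/d$. Lemma \ref{l:par} and a Neumann series solve the first equation, with $\|\psi^\perp\|_\cX\lesssim\rho\mathsf w$. Orthogonality gives $\ip{Y_X}{m_1(D)\psi^\perp}=O(\rho\mathsf w/d)$. As $\ip Y{Y'}=0$, we also have
\[
\ip{Y_{X(t)}}{Y_{X(t')}}=1+O\big((1+|t-t'|)^Cd^{-2}\big).
\]
Consequently $F$ is affine in $b$, and
\begin{equation}\label{F}
F=-V_0b-\ip{Y_X}{R_+}+O(\rho^2\mathsf w)=O\big(\mathsf w/(d\hd)\big).
\end{equation}
We invert $3-m_1(D)$ by setting
\[
b=e^{-i\omega t}B+m_2(D)F,\qquad B=\frac i{2\omega}\int_{-\infty}^te^{i\omega t'}F\,dt',\qquad m_2=\frac1{3-m_1}-\frac1{2\omega(\omega-\Omega)} .
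\]
The symbol $m_2$ is smooth, and its kernel is a rapidly decaying measure. On horizontal lines,
\[
\int_{-\infty}^t\frac{\varpi}{d\hd}\,dt'\lesssim\Big(\frac1\kappa+\frac1{C_1}+\frac1\tau\Big)\varpi(t).
\]
So the equation for $b$ is a contraction in the norm with weight $\mathsf w$. This proves \eqref{Best}. For $\Re t\ge0$, \eqref{Rplus} and \eqref{F} give $\dot B=-\frac i{2\omega}(\Re V_0)B+O(\rho^2\mathsf w|e^{i\omega t}|)$, which proves the last claim.
\end{proof}

\subsection{The inner limit}\label{ss:inner}

\begin{lemma}\label{l:amp}
Problem \eqref{volt} has a unique continuous solution. It satisfies $I_{5/3}(\omega)<\cF(\omega)<\infty$, and $2|B(T)|=(1+o(1))a$.
\end{lemma}

\begin{proof}
We use the variable $\xi=\tau+it$, for which $D=-\partial_\xi$ and $d=|\xi|$. Define $r$, $p$ and $\hat B$ by
\[
\phi_0(t,0)=\frac1{is_0r},\qquad\psi(t,0)=-is_0\phi_0(t,0)^2p,\qquad\hat B=s_0^{-1}e^{\omega\tau}B .
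\]

\emph{Step 1: Compactness.} By Montel's theorem, any sequence $\eps\to0$ has a subsequence along which $r,p,\hat B$ converge locally uniformly in $\Re\xi>\kappa$. We use the same letters for the limits. By \eqref{sing} and Lemmas \ref{l:slow} and \ref{l:fast},
\begin{equation}\label{rp}
r=\xi^{1/3}+O(|\xi|^{-5/3}),\qquad p=O(e^{-1.7\Re\xi}).
\end{equation}
Now use \eqref{Best} and $Y/H'=\sqrt{3/2}\,\sinh$. On the line $\Re\xi=2\kappa$ they give, for some constant $B_\infty$,
\begin{equation}\label{pinf}
\hat B=B_\infty\mathbf 1_{\Im\xi>0}+O(|\xi|^{-1}),\qquad p=-\sqrt{3/2}\,\hat Be^{-\omega\xi}+O(|\xi|^{-1}).
\end{equation}
On the corresponding $t$-line, the integral of $\rho^2$ over $\Lambda\le\Re t\le T$ is $O(\Lambda^{-1}+\tau^{-2})$. By Lemma \ref{l:fast}, this bounds the change in $|\hat B|$ there. On the vertical segment from this line down to $t=T$, \eqref{Best} shows that $B$ changes by $O(e^{-1.8\tau})$. Letting first $\eps\to0$ and then $\Lambda\to\infty$, we obtain
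\begin{equation}\label{BT}
s_0^{-1}e^{\omega\tau}|B(T)|\to|B_\infty| .
\end{equation}

\emph{Step 2: Matching at the impurity.} In this step primes denote $x$-derivatives, and constants may grow polynomially in $|\xi|$ along $\Re\xi=2\kappa$. Let $\varphi$ be $\partial_\xi\phi_0$ or $\psi$. Correspondingly let $P$ be $\partial_\xi r$ or $p$, so that $\varphi(0)=-is_0\phi_0(0)^2P$. In each half strip,
\[
\phi_0''=W'(\phi_0)+f_0,\qquad\varphi''=W''(\phi_0)\varphi+f,\qquad\|\varphi\|_\cX+\|f_0\|_\cX+\|f\|_\cX\lesssim s_0 .
\]
The Wronskian $\cW=\phi_0'\varphi'-\phi_0''\varphi$ satisfies $\cW'=\phi_0'f-f_0'\varphi$. On the edge $[0,i\pi/4]$ we have $|\phi_0'|\asymp z^{-2}$, $\cW_\pm'=O(s_0z^{-4})$ and $[\cW]'=O(s_0z)$. Integrating down from $i\pi/4$ gives $\cW_\pm=O(s_0z^{-3})$. Since $(\varphi/\phi_0')'=\cW/\phi_0'^2$, integrating up from $0$ then gives
\begin{equation}\label{match}
\frac{\varphi}{\phi_0'}(x)=\frac{\varphi}{\phi_0'}(0)+O(s_0z^2),\qquad[\cW](x)=[\cW](0)+O(s_0z^2).
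\end{equation}

Similarly, $(\phi_0'^2-2W(\phi_0))'=2\phi_0'f_0$. At $x=0\pm$ it follows that $\phi_0'=-(1+o(1))\phi_0^2$ and $\phi_0''=(2+o(1))\phi_0^3$. The bound on $\cW$ then gives $\varphi'=-2\phi_0\varphi+o(s_0^{-2})$ there. The jumps at $x=0$ are $[\phi_0']=-\eps W'(\phi_0)$, $[\varphi']=-\eps W''(\phi_0)\varphi$ and $[\phi_0'']=0$. As $\eps=\frac4{27}s_0^6$, we find
\[
[\cW](0)=10\eps\phi_0(0)^4\varphi(0)+o(s_0)=is_0\big(\tfrac{40}{27}r^{-6}P+o(1)\big).
\]
Along a further subsequence, $\varphi/(is_0)$ converges with its $x$-derivative, away from $x=0$, to a limit $\hat\varphi$. By \eqref{match}, as $x\to0$ along the edge,
\begin{equation}\label{bc}
-x^2\hat\varphi_\pm\to P,\qquad\big[\coth'(x)\hat\varphi'-\coth''(x)\hat\varphi\big]\to\tfrac{40}{27}r^{-6}P .
\end{equation}

\emph{Step 3: The inner equation.} All our limits are holomorphic and polynomially bounded in $\Re\xi\ge2\kappa$. Each is therefore the Laplace transform of a distribution on $\Omega\ge0$, which we call its \emph{density}. The multiplier $m(D)$ multiplies the density by $m(\Omega)$. The polynomial bounds allow us to pass to the limit in the multipliers and to take densities in \eqref{bc}.

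Let $L_*=-\partial_x^2+4+6/\sinh^2x$. Let $\hat\varphi_1$ and $\hat\varphi_2$ be the limits for the two choices of $\varphi$, and let $\hat R=\lim R/(is_0)$. In each half strip,
\[
(L_*-D^2)\hat\varphi_1=\partial_\xi\hat R,\qquad(L_*-m_1(D))\hat\varphi_2=-\chi_+(D)\hat R .
\]
The densities of $\hat\varphi_2$ and $\hat R$ vanish for $\Omega<1.7$. So, for $0<\Omega<\omega$, the density of $\hat\varphi_1+\partial_\xi\hat\varphi_2$ is annihilated by $L_*-\Omega^2$. Being bounded as $\Re x\to\pm\infty$, it is a multiple of
\[
e_\pm=e^{\mp kx}(3\coth^2x\pm3k\coth x+k^2-1),\qquad k=\sqrt{4-\Omega^2}.
\]
Since $e_\pm\sim3x^{-2}$ at the origin, \eqref{bc} shows that both multiples equal $-\frac13$ times the density of $\partial_\xi(r+p)$. The difference $e_+-e_-$ is $O(x^3)$, and $\coth'(x)=-\frac13e_++O(1)$. Moreover $e_+e_-'-e_+'e_-=-2k\Omega^2(3-\Omega^2)$. The second condition in \eqref{bc} therefore says that the densities of
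\[
\tfrac29D^2(3-D^2)\sqrt{4-D^2}\;\partial_\xi(r+p)\qquad\text{and}\qquad\tfrac{40}{27}\,\partial_\xi\big(r^{-6}p-\tfrac15r^{-5}\big)
\]
agree on $(0,\omega)$.

Let $q$ be the density of $\xi^{1/3}-r-p$, and let $\cF$ be that of $r^{-5}-5r^{-6}p$. On $\Omega>0$ the density of $\xi^{-\alpha}$ is $I_\alpha$, and $\Omega^2I_{-1/3}=-\frac29I_{5/3}$. So we have obtained the first equation of \eqref{volt}.

The function $r^{-5}-5r^{-6}p$ is integrable on vertical lines. Hence $\cF$ is continuous on $\R$, and $q$ is continuous on $(0,\omega)$. Inverting the Laplace transform on $\Re\xi=1/\Omega$ and using \eqref{rp} gives $q=O(\Omega^{2/3})$. Finally, $r^{-5}-5r^{-6}p$ differs from $(r+p)^{-5}$ by $O(e^{-3.4\Re\xi})$, which does not affect the density on $(0,\omega)$. The binomial expansion of $(r+p)^{-5}$ about $\xi^{1/3}$, on a line far to the right, gives the second equation of \eqref{volt}. Uniqueness and the lower bound for $\cF(\omega)$ are shown in Appendix \ref{a:volt}.

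\emph{Step 4: The pole at $\Omega=\omega$.} By \eqref{volt},
\[
q=\frac{2\cF(\omega)+o(1)}{9\omega(\omega-\Omega)}\qquad\text{as }\Omega\uparrow\omega .
\]
By \eqref{rp}, \eqref{pinf} and Plancherel's theorem, $q$ is also the sum of a square integrable function and a simple pole with residue of modulus $\sqrt{3/2}\,|B_\infty|/(2\pi)$. The residues must agree, so $|B_\infty|=\frac{4\sqrt2\pi}{27}\cF(\omega)$. This value does not depend on the subsequence. Since $s_0=(27\eps/4)^{1/6}$, the lemma follows from \eqref{BT} and \eqref{vc}.
\end{proof}

\subsection{Return to real time}\label{ss:real}

For real $t$ we have $s=z=1$ on the real $x$-axis, $u\asymp1/d$ and $\|\cdot\|_{H^1}\lesssim\|\cdot\|_\cX$. Let $\chi_T$ be a smooth cut-off, equal to one on $[-T,T]$ and supported in $[-T-1,T+1]$. Define
\[
\Phi=\phi_0+2\chi_T\Re\psi+c_1(t)|x|e^{-|x|},
\]
where $c_1=O(e^{-3.4\tau})$ is chosen so that the jump condition holds exactly. Time derivatives of $\psi$ are bounded by Cauchy's estimate on unit discs. The residual of $\Phi$ in \eqref{pde} lies in $L^2$ and consists of the following terms.
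\begin{itemize}
\item The term $(1-\chi_T)R$ is supported in $|t|\ge T$. It is $O(e^{-1.7\tau}d^{-2})$ by \eqref{filter}, the negative frequencies being conjugate to the positive ones.
\item The terms $\chi_T(R-2\Re R_+)$ and $2\chi_T\Re(m_1(D)-D^2)\psi$ are $O(e^{-1.9\tau})$. For frequencies above $1.9$ we shift to the top of $\Sigma$. For the frequencies of $\psi$ below $1$ we shift to the bottom, which gives $O(e^{\tau/2}e^{-2.55\tau})$.
\item The terms nonlinear in $\psi$, and those containing $c_1$, are $O(e^{-3.4\tau})$ and supported in $|t|\le T+1$.
\item The terms containing derivatives of $\chi_T$ are $O(\tau e^{-1.75\tau})$ near $t=-T$. On $[T,T+1]$ they equal $a\beta Y_X+o(a)$, by Lemmas \ref{l:fast} and \ref{l:amp}, where
\[
\beta=(\partial_t^2+3)\big(\chi_T\cos(\omega t-\arg B(T))\big)\mathbf 1_{t>0}.
\]
\end{itemize}
Integration by parts gives $|\int\beta e^{i\omega t}dt|=\omega$. Apart from $a\beta Y_X$, every term is $o(u^2)$ and has time integral $o(a)$.

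Define the position of $\Phi(t)$ by the orthogonality condition in \eqref{orb}. It differs from $X_0+y$ by $O(e^{-1.7\tau})$ in $C^2$, and only for $|t|\le T+1$. So it can be used as the parameter $X$, with inverse function $\mathsf t(X)$ and speed $\tilde u(X)$. Lemma \ref{l:slow} gives $\|\eta\|_{H^1}+d\|\dot\eta\|_{H^1}\lesssim\mu u$. Cauchy's estimate on discs of radius $\tau/4$ gives $\|\ddot\eta\|_{H^1}\lesssim\mu^2u^2$. The stated bounds on $\zeta$ and $\tilde u$ follow, and Theorem \ref{t:sep} is proved.

\section{Bounce analysis when $v=O(v_c)$}\label{s:bounce}

In this section we prove Theorem \ref{t:map}, except for the final escape. From now on $\phi$ is the solution with data \eqref{kink}, $X(t)$ is its position, and $v/v_c\in[\delta,1/\delta]$. Since $x_0\ge\eps^{-1/2}$, we have $u(x_0)=o(a)$, and so
\[
K:=E-M=\tfrac12Mv^2+o(a^2).
\]

\subsection{Dynamics far from the impurity}

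The momentum $P=-\ip{\phi_t}{\phi_x}$ satisfies
\begin{equation}\label{flux}
\dot P=-\tfrac\eps2W'(\phi(t,0))\big(\phi_x(t,0+)+\phi_x(t,0-)\big).
\end{equation}
To bound the traces, note that a solution of $f_{tt}-f_{xx}=F$ in $x\ne0$ obeys
\begin{equation}\label{trace}
\frac d{dt}\int\sgn(x)f_tf_x\,dx=-\frac12\sum_\pm(f_t^2+f_x^2)(0\pm)+\int\sgn(x)Ff_x\,dx .
\end{equation}
Apply this to the difference between $\phi$ and a static or travelling kink. On a time interval of length at most one, the $L^2$ norm of the traces of this difference is then bounded by the supremum of its energy norm.

\begin{lemma}\label{l:far}
Fix $\Lambda$, and let $\mathcal H=P^2/(2M)-\frac12Mu(X)^2$. While $u(X)\le\Lambda a$, we have
\begin{gather}
\|\phi-H_X\|_{H^1}+\|\phi_t\|\lesssim a,\qquad P=M\dot X+O(a^2),\qquad\int_t^{t+1}|\dot P-Muu'|\lesssim\mu a^2,\label{far}\\
\|\phi-H_X\|_{H^1}^2+\|\phi_t+\dot XH_X'\|^2\lesssim K-\mathcal H+o(a^2).\label{split}
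\end{gather}
In particular, $\mathcal H$ changes by $o(a^2)$ over times $O(\mu^{-1/2}/a)$ spent in this region.
\end{lemma}

\begin{proof}
We have $E_0-M=K+\eps W(\phi(0))\lesssim a^2+\eps\|\phi-H_X\|_{H^1}^2$. So \eqref{orb} gives the first bound, and differentiating the orthogonality condition gives the second. The third follows from \eqref{flux} and the trace estimate, because $|H'(X)|+|H''(X)|\lesssim a/\mu$. For \eqref{split}, expand $E_0$ about $H_X$ and use $\eps W(\phi(0))=\frac12Mu^2+o(a^2)$. Finally, \eqref{far} shows that $\mathcal H$ changes by $O(\mu a^3)$ per unit time.
\end{proof}

Here $uu'=-(2+o(1))\sgn(X)u^2$. By \eqref{far} and Gronwall's inequality, on the time scale $1/a$ the position is asymptotic to a solution of $\ddot X=-2\sgn(X)u^2$. If $2\mathcal H/M=-\mathsf v^2$ with $\mathsf v\asymp a$, this solution is
\begin{equation}\label{turn}
1/u(X(t))=\mathsf v^{-1}\big(\sin(2\mathsf v(t-t_*))+o(1)\big).
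\end{equation}

\begin{lemma}\label{l:app}
There is a first time $t_0$ at which $u(X)=a$. At this time $X<0<\dot X$, and $\|\phi-H_X\|_{H^1}+\|\phi_t+\dot XH_X'\|=o(a)$.
\end{lemma}

\begin{proof}
The quantity
\[
E_0-vP-\frac M\gamma=\frac12\|\phi_t+v\phi_x\|^2+\int\Big(\frac{\phi_x^2}{2\gamma^2}+W(\phi)\Big)dx-\frac M\gamma
\]
vanishes at $t=0$. After rescaling $x$, coercivity shows that it controls $\varrho^2$, where $\varrho$ is the energy distance to a kink of speed $v$ with modulated centre $\tilde X$. Also $|\dot{\tilde X}-v|\lesssim\varrho$.

Put $\hat u=\mu e^{-2\gamma|\tilde X|}$. Suppose that $\varrho\le C_0\hat u$ and $\hat u\le\delta_1a$ on $[0,t]$, with $C_0\delta_1$ small. Then $\dot{\tilde X}\ge v/2$, so $v\int_0^t\hat u^2\lesssim\hat u(t)^2$. Conservation of $E$, together with \eqref{flux} and the trace estimate, gives
\[
\varrho(t)^2\lesssim\eps W(\phi(t,0))+v\int_0^t|\dot P|\lesssim(1+\eps C_0^2)\hat u(t)^2 .
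\]
The bootstrap closes for a large fixed $C_0$. Hence $\hat u$ reaches $\delta_1a$, and at that time $K-\mathcal H=O(\delta_1a^2)+o(a^2)$. By Lemma \ref{l:far} the kink goes on to reach $u=a$ within a time $O(1/a)$, with the same bound on $K-\mathcal H$. Since $\delta_1$ is arbitrary, \eqref{split} proves the claim.
\end{proof}

\subsection{Dynamics of the internal mode}

Write $\phi=\Phi(X)+\eta$, so that $\eta\perp H_X'$, and let $\cL=\cV''(\Phi(X))$. As a form on $H^1$, the difference $\cL-L_X$ and its first $X$-derivative are $O(\eps)$, while its second derivative is $o(1)$. So the compression of $\cL$ to the complement of $H_X'$ has a normalised eigenfunction $\tilde Y=Y_X+O(\eps)$, with two bounded $X$-derivatives in $H^1$. Its eigenvalue $\tilde\omega^2$ satisfies $|\tilde\omega-\omega|+|\tilde\omega'|\lesssim\eps$. Since $\cL H_X'=O(\mu u)$ in $H^{-1}$, we have $\cL\tilde Y=\tilde\omega^2\tilde Y+O(u)H_X'$. Define $\alpha(t)$ by
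\begin{equation}\label{alpha}
\dot\alpha=-i\tilde\omega\alpha-ia\beta(\mathsf t(X))/\tilde\omega,\qquad\alpha(t_0)=0 .
\end{equation}

\begin{lemma}\label{l:mode}
Fix $C_0$ and $N$. On any interval $[t_0,t_*]$ of length at most $C_0/a$ which contains at most $N$ bounces,
\[
\|\eta-(\Re\alpha)\tilde Y\|_{H^1}+\|\eta_t-\tilde\omega(\Im\alpha)\tilde Y\|=o(a),\qquad|\alpha|\lesssim a,
\]
and
\begin{equation}\label{speed}
\dot X^2=(1+o(1))u^2+v^2-\tfrac94|\alpha|^2+o(a^2).
\end{equation}
\end{lemma}

\begin{proof}
We argue by continuity, under the assumption $\|\eta\|_{H^1}+\|\eta_t\|+|\alpha|\le C_2a$ with $C_2$ large. Put $U=u+a$ and $g=\dot X^2-\tilde u^2$.

\emph{Step 1: The position.} Let $\Delta(X)=\frac12\tilde u^2\|\partial_X\Phi\|^2+\cV(\Phi)-M$. It vanishes at $\pm\infty$, and \eqref{res} gives $\Delta'=\ip{a\beta Y_X+R_1}{\partial_X\Phi}$. Now $\ip{Y_X}{\partial_X\Phi}=O(\eps)$ and $|\int_0^XdX'/u|\lesssim1/u(X)$. Therefore $\Delta=o(u^2)$ and $\int|\Delta|\,dX/u=o(a)$.

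Orthogonality gives $\ip{\partial_X\Phi}{\eta_t}=O(a(|\dot X|+u))$, and \eqref{res} gives $\|\cV'(\Phi)\|\lesssim u^2$. Expanding the energy, we obtain
\begin{equation}\label{en}
\tfrac12\|\partial_X\Phi\|^2g=K-\Delta-\tfrac12\|\eta_t\|^2-\tfrac12\ip{\cL\eta}\eta+O\big(a(U^2+\dot X^2)\big).
\end{equation}
Hence $|\dot X|\lesssim U$, and $|\dot X|\ge u/2$ in the region $u\ge\Lambda a$ when $\Lambda$ is large. This region has length $O(\tau)$. It is entered at most $N+1$ times and is crossed monotonically. Consequently
\begin{equation}\label{ints}
\int U^2dt\lesssim\mu,\qquad\int\mu U\,dt\lesssim1 .
\end{equation}
We write $\mathfrak n$ for any non-negative function with $\int\mathfrak n\,dt=o(a)$. Examples are $aU^2$, $\eps aU$, $o(a^2)$, $o(a)|\beta|$, $\|R_1\|$ and $|\Delta|$. In particular, $|g|\lesssim a^2+\mathfrak n$.

With $\lambda=\ddot X-\tilde u\tilde u'$, the equation for $\eta$ is
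\begin{equation}\label{eta}
\eta_{tt}+\cL\eta=-a\beta Y_X-R_1-g\,\partial_X^2\Phi-\lambda\,\partial_X\Phi-(1-\eps\delta_0)(6\Phi\eta^2+2\eta^3).
\end{equation}
Pair it with $H_X'$ and differentiate the orthogonality condition twice. This gives $|\ddot X|\lesssim U^2$ and $|\lambda|\lesssim aU+\mathfrak n$.

\emph{Step 2: Correctors.} Let $J(X)\perp H_X',\tilde Y$ solve $(\cL-\tilde\omega^2)J=-2\partial_X\tilde Y$ modulo $H_X'$. This is possible because $\partial_X\tilde Y\perp\tilde Y$, and both $J$ and $\partial_XJ$ are bounded in $H^1$. On odd functions $L_0$ is invertible and $L_0-12$ has dense range. So, given $\delta_2>0$, there are real odd functions $\varphi_0,\varphi_1,\varphi_2\in H^2$ with
\[
L_0\varphi_0=-\tfrac2MH'',\qquad L_0\varphi_1=\tfrac3MH''-3HY^2,\qquad\|(L_0-12)\varphi_2+3HY^2\|\le\delta_2 .
\]
We evaluate them at $x-X$. Put $A=\Re\alpha$ and $A_1=\tilde\omega\Im\alpha$, so that $\dot A=A_1$ and $\dot A_1=-\tilde\omega^2A-a\beta+O(\eps aU)$. Define remainders $r_1\perp H_X'$ and $r_2$ by
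\begin{align*}
\eta&=A\tilde Y+\dot XA_1J+K\varphi_0+|\alpha|^2\varphi_1+\Re(\alpha^2)\varphi_2+r_1,\\
\eta_t&=A_1\tilde Y+\dot XA(\partial_X\tilde Y-\tilde\omega^2J)+2\omega\Im(\alpha^2)\varphi_2+r_2,
\end{align*}
and let $\varrho=\|r_1\|_{H^1}+\|r_2\|$. By Lemma \ref{l:app}, $\varrho(t_0)=o(a)$. From \eqref{en},
\begin{equation}\label{g}
g=\tfrac2M\big(K-\tfrac32|\alpha|^2\big)+O(a\varrho+|\Delta|+aU^2)+o(a^2).
\end{equation}
Also $6\Phi\eta^2+2\eta^3=3H_XY_X^2(|\alpha|^2+\Re\alpha^2)+O(a\varrho)+o(a^2)$ in $L^2$.

Substitute these expressions in \eqref{eta}. The corrector $J$ cancels the term $2\dot XA_1\partial_X\tilde Y$, and the $\varphi_j$ cancel the quadratic terms. There remains
\[
\dot r_1=r_2+F_1,\qquad\dot r_2+\cL r_1=F_2+\lambda_1H_X'+c_0\delta_0,
\]
where
\[
\|F_1\|_{H^1}\le\mathfrak n,\qquad\|F_2\|\lesssim a\varrho+\delta_2a^2+\mathfrak n,\qquad|\lambda_1|\lesssim aU,\qquad|c_0|\le C(\delta_2)\eps a^2 .
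\]
The implicit constants do not depend on $\delta_2$, although $\mathfrak n$ does.

\emph{Step 3: Energy estimate.} Let
\[
Q=\tfrac12\|r_2\|^2+\tfrac12\ip{\cL r_1}{r_1}+\int\big(\dot X+\mu U\sgn x\big)r_2\,\partial_xr_1\,dx\asymp\varrho^2,
\]
and let $\mathcal T=\sum_\pm(r_2^2+(\partial_xr_1)^2)(0\pm)$. The contributions to $\dot Q$ are as follows.
\begin{itemize}
\item The motion of the potential combines with the momentum term to give $\frac12\dot X\int W'''(\Phi)(\partial_X\Phi+\partial_x\Phi)r_1^2+O(\eps UQ)$. Since $\|\partial_X\Phi+\partial_x\Phi\|\lesssim\mu u$, this is $O(\mu UQ)$. Differentiating $\dot X$ and $U$ gives $O(U^2Q)$.
\item As in \eqref{trace}, the term with $\sgn x$ gives $-\frac12\mu U\mathcal T+O(\mu UQ)$, apart from sources.
\item The other boundary terms are $c_0r_2(0)-\frac12\dot X[(\partial_xr_1)^2]$, where $|[\partial_xr_1]|\lesssim\eps\varrho+|c_0|$. They are at most $\frac12\mu U\mathcal T+C\mu UQ+Cc_0^2/(\mu a)$. The last term is $o(a^3)$.
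\item Since $r_1\perp H_X'$, we have $|\ip{H_X'}{r_2}|\lesssim U\varrho+\mathfrak n$. So $\lambda_1$ contributes $O(\mathfrak n\varrho+a\mathfrak n)$.
\item The sources $F_1,F_2$ contribute $O(aQ+(\delta_2a^2+\mathfrak n)\varrho)$.
\end{itemize}
Altogether,
\[
\dot Q\lesssim(a+\mu U+U^2)Q+(\delta_2a^2+\mathfrak n)\sqrt Q+a\mathfrak n .
\]
By \eqref{ints} and Gronwall's inequality, $\varrho\lesssim\delta_2a+o(a)$. As $\delta_2$ is arbitrary, the first claim follows, and \eqref{g} gives \eqref{speed}. Each passage through the support of $\beta$ takes a time $1+o(1)$. Thus $|\alpha|\le C(N+1)a$ with $C$ independent of $C_2$, which closes the continuity argument.
\end{proof}

\subsection{The separatrix map}

Let $t_j$ be the $j$-th time at which $\mathsf t(X(t))=T$, and put $\theta(t)=\int_{t_0}^t\tilde\omega\,dt'$. On the support of $\beta$ we have $u\gg a$. So \eqref{speed} gives $\mathsf t(X(t))=T\pm(t-t_j)+o(1)$ there, with the sign of $\dot X$. By \eqref{alpha}, the $j$-th passage changes $\alpha e^{i\theta}$ by
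\[
ae^{i(\theta(t_j)+\vartheta_\pm)}+o(a),\qquad e^{i\vartheta_\pm}=-\frac i\omega\int\beta(T\pm t)e^{i\omega t}dt,\qquad|\vartheta_\pm|\le\pi .
\]
Between passages $\alpha e^{i\theta}$ is constant. Define $\theta_j=\theta(t_j)+\vartheta_\pm-\theta(t_1)-\vartheta_+$. The crossings are transversal, so $\theta_j$ is continuous in $v$.

Take $\Lambda$ large. Each crossing of the region $u\ge\Lambda a$ contains exactly one bounce and one time $t_j$, and lasts for a time $O(1/(\Lambda a))$. The first crossing occurs by Lemmas \ref{l:far} and \ref{l:app}. At the end of the $j$-th crossing $|\alpha|=a(|Z_j|+o(1))$, so \eqref{speed} gives
\begin{equation}\label{exit}
2\mathcal H/M=v_c^2\big(w^2-|Z_j|^2+o(1)\big).
\end{equation}
Suppose that $|Z_j|\ge w+\delta$. By \eqref{turn} the kink turns and crosses again, with
\[
t_{j+1}-t_j=\frac{\pi}{2v_c\sqrt{|Z_j|^2-w^2}}+O\Big(\frac1{\Lambda a}\Big)+o\Big(\frac1a\Big).
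\]
In particular the total time remains $O(1/a)$, so Lemma \ref{l:mode} applies inductively. Since $\Lambda$ is arbitrary and $\tilde\omega=\omega+O(\eps)$, we obtain \eqref{phase}. This proves Theorem \ref{t:map}(a).

\section{Persistence of the escape for all time}\label{s:esc}

The escaping kink may be accompanied by oscillations whose energy is comparable with its kinetic energy. We have no decay estimate for them. The following theorem shows that they cannot bring the kink back. Together with \eqref{exit}, it proves Theorem \ref{t:map}(b).

\begin{theorem}\label{t:esc}
Suppose that at some time $u(X)=\Lambda a$, $X\dot X>0$ and $2\mathcal H/M=\mathsf v^2$, where $\Lambda$ is fixed and $\mathsf v\asymp a$. Then $|\dot X|\ge\mathsf v-o(a)$ at all later times.
\end{theorem}

\begin{proof}
By the symmetry $\phi\mapsto-\phi(t,-x)$ we may assume that $X>0$. Lemma \ref{l:far} proves the claim for a time $\mu^{-1/2}/a$. Reset the clock at the end of this period. Then $X(0)\ge\frac12\log(1/a)+\mu^{-1/3}$.

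Put $\Xi(t)=\mu^{-1/3}+\mathsf vt/2$, and consider any time interval starting at $0$ on which $\dot X\ge\mathsf v/2$. By \eqref{far}, the function $f=\phi+1$ has energy norm $O(a)$ on $x<\Xi(t)$. It suffices to show that $P(t)\ge P(0)-o(a)$, uniformly in the length of the interval. Indeed $P=M\dot X+O(a^2)$, so a continuity argument then finishes the proof.

For $x>0$, the densities $\mathsf e=\frac12(\phi_t^2+\phi_x^2)+W$ and $\mathsf p=-\phi_t\phi_x$ satisfy $\mathsf e_t+\mathsf p_x=0$ and $\mathsf p_t+(\mathsf e-2W)_x=0$. So there is a potential $\mathcal A$ with
\[
\mathcal A_t=\int_x^\infty\mathsf p,\qquad\mathcal A_x=M-\int_x^\infty\mathsf e,\qquad\mathcal A_{xx}=\mathsf e,\qquad\mathcal A_{tt}=\mathsf e-2W .
\]
On $0<x<\Xi$ we have $\mathcal A_t=P+O(a^2)$ and $\mathcal A_x=O(a^2)$. By the wave equation, $\mathcal B=\mathcal A-\frac14f^2$ satisfies
\begin{equation}\label{Btt}
\mathcal B_{tt}=f_x^2-\tfrac14(f^2)_{xx}+O(|f|^3)
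\end{equation}
there. Let $\chi\ge0$ be a smooth function of unit mass supported in $[-1,1]$, and let $\ell=\Xi^{9/20}$. For $\ell^2\le y\le3\ell^2$, define the $C^2$ function
\[
\mathcal M(t,y)=\int\chi(\sigma)\mathcal B(t,y+\ell\sigma)\,d\sigma-C_3a^2\frac{(y-2\ell^2)^2}{\ell^2}.
\]
The integral varies by $O(a^2\ell^2)$ over this range of $y$. So, for a large fixed $C_3$, every maximiser $y=y(t)$ satisfies $|y-2\ell^2|\le\ell^2/2$.

At a maximiser, the second difference of $\mathcal M$ in $y$ with step $3\ell$ is non-positive. Since $\mathcal A_{xx}=\mathsf e\ge0$, the contribution of $\mathcal A$ to this difference is at least $\ell\,\mathsf m$, where $\mathsf m=\int_{|x-y|<\ell}\mathsf e\,dx$. All other contributions are $O(a^2)$. Thus little energy lies near a maximiser:
\[
\mathsf m\lesssim a^2/\ell .
\]

Next differentiate twice in $t$, with $y$ held fixed at a maximiser. The integral term gives
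\[
\int\chi(\sigma)\big(\mathcal B_{tt}+2\dot\ell\sigma\mathcal B_{tx}+\dot\ell^2\sigma^2\mathcal B_{xx}+\ddot\ell\sigma\mathcal B_x\big)d\sigma .
\]
We use \eqref{Btt} and move all $x$-derivatives of $f^2$ and $ff_t$ onto $\chi$. We also have $|\dot\ell|\lesssim a\ell/\Xi$ and $|\ddot\ell|\lesssim a^2\ell/\Xi^2$. Including the penalty term, we find
\[
\mathcal M_{tt}\ge-C\Big(\frac{\mathsf m}{\ell^3}+\frac{\mathsf m^{3/2}}\ell+\frac{a\,\mathsf m}\Xi+\frac{a^4\ell^2}{\Xi^2}\Big)\ge-Ca^2\,\Xi^{-11/10}.
\]
Thus, at every time, $\max_y\mathcal M$ is touched from below by a $C^2$ function whose second derivative obeys this bound. It therefore becomes convex after adding a second primitive of $Ca^2\Xi^{-11/10}$. The subgradients of a convex function are monotone, so
\[
\mathcal M_t(t,y(t))+Ca^2\int_0^t\Xi^{-11/10}dt'
\]
is non-decreasing. The last term is $O(a\mu^{1/30})$ for all $t$, and $\mathcal M_t=P+O(a^2)$. Hence $P(t)\ge P(0)-o(a)$, as required.
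\end{proof}

\section{Discussion}\label{s:disc}

We have shown that every sufficiently weak attractive point impurity reflects the $\phi^4$ kink on exponentially many intervals of incoming speeds. In Section \ref{s:sep} we computed the energy left in the internal mode by one crossing. In Section \ref{s:bounce} we showed that successive crossings add to this mode with rapidly varying phases. In Section \ref{s:esc} we proved that an escape is final. The reflection can be almost elastic, because $\delta$ is arbitrary in the proof of Theorem \ref{t:main} and each window found there contains a speed with $|Z_n|\le\delta$.

The proof confirms the energy exchange mechanism of \cite{CSW,FKV}, and shows that for weak impurities the internal mode alone stores the energy to leading order. The continuous spectrum nevertheless affects the critical speed, through the factor $(4-\Omega^2)^{-1/2}$ in \eqref{volt}. A Melnikov calculation, which forces the internal mode along the rigid motion $X_0$, amounts to putting $q=0$ in the series for $\cF$. It replaces $\cF(\omega)$ by the strictly smaller number $I_{5/3}(\omega)$, and so gives the wrong constant in \eqref{vc}.

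Several questions remain. Our results concern speeds comparable with $v_c$, and the required smallness of $\eps$ depends on the number of bounces. We do not know whether the hierarchy of windows terminates for fixed $\eps$, nor whether the kink is captured for ever at some speeds between the windows. Both questions involve the radiation damping of the internal mode, which is expected to act on the time scale $a^{-2}$. The moderate impurity strengths simulated in \cite{FKV}, and the kink--antikink collisions of \cite{CSW}, have no small parameter and are not covered. Neither is the sine-Gordon problem \cite{KFV}, where the kink has no internal mode.

\appendix
\section{Resolvent estimates}\label{a:res}

Here we prove Lemma \ref{l:res}. With $k=\sqrt{4-\lambda}$, the equation $(L_X-\lambda)e=0$ has the solutions
\[
e_\pm=e^{\mp k(x-X)}\big(3H_X^2\pm3kH_X+k^2-1\big),
\]
whose Wronskian is $2k(k^2-1)(k^2-4)$. For $\lambda\ne0,3$ they define the resolvent on the real axis. Its poles at $0$ and $3$ are simple, and the residues are given by the projections onto $H_X'$ and $Y_X$. By the maximum principle, it suffices to bound these projections, and to bound $(L_X-\lambda)^{-1}$ for $\lambda$ away from $0$ and $3$.

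The only singularity near the half strips is $x=X-i\pi/2$. It is a regular singular point with exponents $-2$ and $3$. On a vertical segment, the solution kernel of the initial value problem is therefore bounded by
\[
C\big(z(x)^3z(x')^{-2}+z(x)^{-2}z(x')^3\big),
\]
and its $x$-derivative by the same expression divided by $z(x)$. Along such a segment $z$ increases with $\Im x$, and $\int(z+s/z)z^{-1}|dx|\lesssim1$.

Let $\|f+c_0\delta_0\|_\cY\le1$. We construct the solution in three stages.

First, solve $(L_X-\lambda)[\eta]=[f]$ upwards along the edge, with $[\eta](0)=0$ and $[\eta]'(0)=-c_0$. The kernel bound gives $|\partial_x^j[\eta]|\lesssim z^{3-j}$.

Second, solve the equation on the line $\Im x=\pi/4$, with the jumps just found at $i\pi/4$. By \eqref{geom} this line is a fixed distance from all singularities. The Green's function is $O(e^{-\Re k|x-x'|})$, where $\Re k>0.4$. Hence $|\eta_\pm|+|\eta_\pm'|\lesssim\nu$ on this line.

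Third, continue $\eta_\pm$ downwards along vertical segments. The kernel bound gives $|\partial_x^j\eta_\pm|\lesssim\nu z^{-2-j}$.

By uniqueness for the initial value problem, $\eta_+-\eta_-$ is the function found in the first stage. So $\eta$ is the resolvent applied to $f+c_0\delta_0$, and $\|\eta\|_\cX\lesssim1$.

Finally, let $\Psi$ be $H_X'$ or $Y_X$. It has no jump and $\|\Psi\|_\cX\lesssim1$. Deforming the contour gives
\[
\ip\Psi{f+c_0\delta_0}=c_0\Psi(0)+\int_0^{i\pi/4}\Psi[f]\,dx+\int_{\Im x=\pi/4}\Psi f\,dx=O(1).
\]

\section{The Volterra equation}\label{a:volt}

Here we prove uniqueness and positivity for \eqref{volt}. Write it as
\[
q=\frac2{9\Omega^2}\Big((G-1)I_{5/3}+G\sum_{j\ge1}\binom{j+4}4I_{(5+j)/3}*q^{*j}\Big),
\]
and use the norm $\sup\Omega^{-2/3}|q|$ on a short interval $(0,\Omega_1)$. Since $0<G-1=O(\Omega^2)$, the inhomogeneous term is positive and bounded in this norm. Since $I_2*\Omega^{2/3}=\frac9{40}\Omega^{8/3}$, the term $j=1$ has operator norm $\frac14+O(\Omega_1^2)$. The remaining terms have Lipschitz constant $O(\Omega_1^2)$ on bounded sets. The right side is thus a contraction on any given large ball when $\Omega_1$ is small, and it preserves positivity. So the solution is unique and positive near $0$.

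Beyond $\Omega_1$ the equation is a regular Volterra equation, and uniqueness follows from Gronwall's inequality. At a first zero of $q$ the right side would be strictly positive, because $G>1$ on $(0,\omega)$. Hence $q>0$ on $(0,\omega)$, and
\[
\cF(\omega)\ge I_{5/3}(\omega)+5(I_2*q)(\omega)>I_{5/3}(\omega).
\]

\begin{thebibliography}{99}

\bibitem{AOM} P.~Anninos, S.~Oliveira and R.~A. Matzner. Fractal structure in the scalar $\lambda(\varphi^2-1)^2$ theory. \emph{Phys. Rev. D}, 44:1147--1160, 1991.

\bibitem{CSW} D.~K. Campbell, J.~F. Schonfeld and C.~A. Wingate. Resonance structure in kink-antikink interactions in $\varphi^4$ theory. \emph{Physica D}, 9:1--32, 1983.

\bibitem{FKV} Z.~Fei, Yu.~S. Kivshar and L.~V\'azquez. Resonant kink-impurity interactions in the $\varphi^4$ model. \emph{Phys. Rev. A}, 46:5214--5220, 1992.

\bibitem{GGS} O.~M.~L. Gomide, M.~Guardia and T.~M. Seara. Critical velocity in kink-defect interaction models: rigorous results. \emph{J. Differential Equations}, 269, 2020. arXiv:1811.03699.

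\bibitem{GGSZ} O.~M.~L. Gomide, M.~Guardia, T.~M. Seara and C.~Zeng. On small breathers of nonlinear Klein-Gordon equations via exponentially small homoclinic splitting. \emph{Invent. Math.}, 240, 2025.

\bibitem{GH04} R.~H. Goodman and R.~Haberman. Interaction of sine-Gordon kinks with defects: the two-bounce resonance. \emph{Physica D}, 195:303--323, 2004.

\bibitem{GH05} R.~H. Goodman and R.~Haberman. Kink-antikink collisions in the $\phi^4$ equation: the $n$-bounce resonance and the separatrix map. \emph{SIAM J. Appl. Dyn. Syst.}, 4:1195--1228, 2005.

\bibitem{GHW} R.~H. Goodman, P.~J. Holmes and M.~I. Weinstein. Interaction of sine-Gordon kinks with defects: phase space transport in a two-mode model. \emph{Physica D}, 161:21--44, 2002.

\bibitem{Graf} G.~M. Graf. Asymptotic completeness for $N$-body short-range quantum systems: a new proof. \emph{Comm. Math. Phys.}, 132:73--101, 1990.

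\bibitem{HM} V.~Hakim and K.~Mallick. Exponentially small splitting of separatrices, matching in the complex plane and Borel summation. \emph{Nonlinearity}, 6:57--70, 1993.

\bibitem{HPW} D.~B. Henry, J.~F. Perez and W.~F. Wreszinski. Stability theory for solitary-wave solutions of scalar field equations. \emph{Comm. Math. Phys.}, 85:351--361, 1982.

\bibitem{KFV} Yu.~S. Kivshar, Z.~Fei and L.~V\'azquez. Resonant soliton-impurity interactions. \emph{Phys. Rev. Lett.}, 67:1177--1180, 1991.

\bibitem{KS} M.~D. Kruskal and H.~Segur. Asymptotics beyond all orders in a model of crystal growth. \emph{Stud. Appl. Math.}, 85:129--181, 1991.

\bibitem{Laz} V.~F. Lazutkin. Splitting of separatrices for the Chirikov standard map. VINITI preprint, 1984. English translation in \emph{J. Math. Sci.}, 128:2687--2705, 2005.

\bibitem{MMT} Y.~Martel, F.~Merle and T.-P. Tsai. Stability in $H^1$ of the sum of $K$ solitary waves for some nonlinear Schr\"odinger equations. \emph{Duke Math. J.}, 133:405--466, 2006.

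\bibitem{MP} S.~Moroni and R.~G. Plaza. Analysis of the sine-Gordon equation with a nonlinear $\delta$-potential. arXiv:2604.21185, 2026.

\bibitem{PZ} B.~Piette and W.~J. Zakrzewski. Scattering of sine-Gordon kinks on potential wells. \emph{J. Phys. A}, 40:5995--6010, 2007.

\end{thebibliography}
\end{document}
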